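\documentclass[11pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\Chat}{\widehat{\mathcal{C}}}
\newcommand{\Xt}{\widetilde{X}}
\newcommand{\Ahat}{\widehat{A}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
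\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\Sk}{\operatorname{Sk}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\lk}{\operatorname{lk}}

\begin{document}

\title[]{The Moyal--Weyl product and\\ the poles of the loop expansion of a knot}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be a knot in the $3$-sphere. The loop expansion of the colored Jones function of $K$ has a pole at each root of the Alexander polynomial. The cylinder over the boundary torus acts on this expansion through a formal Weyl algebra, and we show that the resulting module is supported on the $\SL_2(\C)$-character variety. We deduce that the reducible character attached to any root, of any multiplicity, is a limit of irreducible characters.

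The same module gives a part of the AJ conjecture for arbitrary knots: the factor of the $A$-polynomial which bifurcates at a simple root divides the classical limit of every recurrence of the colored Jones function, and it is determined by this function. As an application, the colored Jones function determines the volume, and the knot up to finite ambiguity, among the hyperbolic knots whose geometric component bifurcates at a simple root.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
{\small \tableofcontents}

\section{Introduction and statement of the results}

Let $K$ be an oriented knot in $S^3$, with exterior $E_K$ and group $\pi$. The preferred longitude is denoted by $\lambda$, and $\mu$ is the meridian with linking number $+1$. Let $\Delta$ be the symmetric Alexander polynomial of $K$, normalized by $\Delta(1)=1$. By a \emph{root} we mean a number $\alpha\in\C^*$ such that $\Delta(\alpha^2)=0$, and we call it \emph{simple} if $\alpha^2$ is a simple zero of $\Delta$. Note that $\pm1$ are never roots.

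\subsection{Deformations of reducible characters}

Let $X$ be the variety of characters of representations $\pi\to\SL_2(\C)$. For $\alpha\in\C^*$, let $\rho_\alpha$ be the abelian representation sending $\mu$ to $\operatorname{diag}(\alpha,\alpha^{-1})$, and let $\chi_\alpha$ be its character. The $\chi_\alpha$ are all the reducible characters, and they form the \emph{abelian line} of $X$.

It follows from the work of Burde and de Rham that $\chi_\alpha$ can be a limit of irreducible characters only if $\alpha$ is a root (see \cite[\S 6]{CCGLS}). The study of the converse goes back to Frohman and Klassen \cite{FK}, who considered $\operatorname{SU}(2)$-representations. For simple roots, the answer is given in \cite{HPS}.

\begin{theorem}[Heusener--Porti--Su\'arez]
\label{th:HPS}
If $\alpha$ is a simple root, then $\chi_\alpha$ lies on exactly two irreducible components of $X$, namely the abelian line and a curve $X_\alpha$ containing irreducible characters. It is a smooth point of both.
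\end{theorem}

\noindent
Multiple roots have been treated under additional hypotheses. For instance, deformations exist when $|\alpha|=1$ and the signature function jumps at $\alpha^2$ \cite{Herald,HK}; see also \cite{BL,Boyer}. To our knowledge, the general case has remained open. Our first result settles it.

\begin{theorem}
\label{th:deformation}
For every knot $K$ and every root $\alpha$, the character $\chi_\alpha$ is a limit of irreducible characters.
\end{theorem}

\subsection{The AJ conjecture}

Let $\Xt$ be the variety of pairs $(\chi,M)\in X\times(\C^*\setminus\{\pm1\})$ such that $\chi(\mu)=M+M^{-1}$. The regular function
\begin{equation}
\label{eq:ell}
\ell:=\frac{\chi(\lambda\mu)-M^{-1}\chi(\lambda)}{M-M^{-1}}
\end{equation}
on $\Xt$ is the eigenvalue of $\lambda$ on the $M$-eigenline of $\mu$. If $Y$ is a component of $\Xt$ whose image under $(M,\ell)$ is a curve, we denote by $A_Y\in\C[M,L]$ an irreducible equation of this curve. The \emph{$A$-polynomial} $A_K\in\Z[M,L]$ is the product of the distinct $A_Y$ other than $L-1$, suitably scaled \cite{CCGLS}.

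Let $J_K(n)\in\Z[q^{\pm1}]$ be the $U_q(\mathfrak{sl}_2)$-invariant of the $0$-framed knot $K$ colored by the $n$-dimensional irreducible module. Our convention is that the unknot has value $(q^n-q^{-n})/(q-q^{-1})$ and that a positive twist contributes $q^{(n^2-1)/2}$. The operators
$$
(Mf)(n):=q^nf(n),\qquad (Lf)(n):=f(n+1)
$$
satisfy $LM=qML$. A \emph{recurrence} of $K$ is a Laurent polynomial $B$ in $q,M,L$ such that $(BJ_K)(n)=0$ for all large $n$. Non-zero recurrences exist \cite{GL}, and the one of least order with coprime integral coefficients is denoted by $\Ahat_K$. The following is the geometric form of the AJ conjecture \cite{Garoufalidis}.

\begin{conjecture}[Garoufalidis]
\label{conj:AJ}
Apart from factors depending only on $M$, the polynomials $\Ahat_K|_{q=1}$ and $(L-1)A_K$ have the same irreducible factors.
\end{conjecture}

\noindent
It has been verified for several families, including certain two-bridge and pretzel knots \cite{Le,LT,LZ}. Detcherry and Garoufalidis \cite{DG} showed that the factors of $A_K$ occur in a particular recurrence built from a diagram, but this recurrence is not known to be minimal. The difficulty is to prove that $J_K$ has no recurrence which misses a given factor. As far as we know, this has been done for general knots only for the factor $L-1$, by means of the \emph{loop expansion} \cite{BG,Rozansky}.

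\begin{theorem}[Bar-Natan--Garoufalidis, Rozansky]
\label{th:MMR}
There are rational functions $Q_j(M)$ without pole at $M=1$ such that, for $q=e^h$ and all $n\geq1$,
$$
(q-q^{-1})\,J_K(n)=\sum_{j\geq0}Q_j(e^{nh})\,h^j\ \in\C[[h]].
$$
Moreover, $Q_0(M)=(M-M^{-1})/\Delta(M^2)$.
\end{theorem}

We will see that the poles of $Q_0$ force non-abelian factors to appear.

\begin{definition}
A root $\alpha$ is \emph{tame} if $\chi_\alpha$ is not a limit of irreducible characters $\chi$ with $\chi(\lambda)=2$. A \emph{bifurcating curve} at $\alpha$ is a one-dimensional component of $\Xt$ through $(\chi_\alpha,\alpha)$ on which $\ell$ is not constant.
\end{definition}

\noindent
Simple roots are tame (Lemma \ref{lem:simple}). All roots are tame if the $0$-surgery on $K$ has finitely many irreducible characters. Here is our main result.

\begin{theorem}
\label{th:main}
Let $\alpha$ be a tame root. Then there is a bifurcating curve $Y$ at $\alpha$ such that $A_Y$ divides $B|_{q=1}$ for every recurrence $B$ of $K$.

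If $\alpha$ is simple, then $Y$ is the unique bifurcating curve at $\alpha$, and the image of the germ of $Y$ at $(\chi_\alpha,\alpha)$ in the $(M,L)$-plane is determined by $J_K$. In particular, so is $A_Y$.
\end{theorem}

\noindent
Theorem \ref{th:deformation} is an immediate consequence. For a root which is not tame there is nothing to prove, and on a bifurcating curve all but finitely many characters are irreducible, since $\ell=1$ on the abelian line. We also obtain one half of Conjecture \ref{conj:AJ} under hypotheses which involve no quantum invariant.

\begin{corollary}
\label{cor:AJ}
The polynomial $(L-1)A_K$ divides $\Ahat_K|_{q=1}$ in each of the following cases:
\begin{enumerate}
\item $A_K$ is irreducible over $\Q$ and $K$ has a tame root;
\item every irreducible component of $X$ contains $\chi_\alpha$ for some simple root $\alpha$.
\end{enumerate}
\end{corollary}

The volume conjecture predicts that $J_K$ determines the hyperbolic volume $\vol(K)$. Let us say that a hyperbolic knot is \emph{visible} if, for some simple root $\alpha$, the curve $X_\alpha$ contains the character of a discrete faithful representation. By Galois conjugation, this holds as soon as there is a simple root and the closure of the set of irreducible characters is irreducible over $\Q$.

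\begin{corollary}
\label{cor:volume}
Let $K$ and $K'$ be hyperbolic knots with $J_K=J_{K'}$. If $K$ is visible, then $\vol(K')\geq\vol(K)$. Thus, among visible knots, the colored Jones function determines the volume, and it determines the knot up to finitely many possibilities.
\end{corollary}

\subsection{The Moyal--Weyl product}

Our method has a parallel in the work of Habiro and Massuyeau on homology cylinders \cite{HM}. They show that the stacking of cylinders over a surface, seen through perturbative invariants, is a Moyal--Weyl product governed by the intersection form. This product respects the filtration by the number of loops, whose lowest level is classical information on the fundamental group. We use a similar structure for the cylinder over the torus $\partial E_K$.

Stacking on $\partial E_K$ makes a formal Weyl algebra $\W$ act on the loop expansion, re-expanded at a root $\alpha$. We prove that $2N$ skeins which vanish on the abelian line cost at least $N$ loops. It follows that the $\W$-module generated by the loop expansion is supported on the germ of $X$ at $\chi_\alpha$. If it were supported on the abelian line, the Weyl relation would give a differential equation without singularity, and $Q_0$ could not have a pole.

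The action of the boundary torus on the colored Jones function is due to Frohman, Gelca and Lofaro \cite{FGL}. Loop expansions with skein insertions are studied by Park \cite{Park}, following \cite{Rozansky}. Garoufalidis \cite{Garoufalidis_signature} already proposed to read properties of the bifurcation at a simple root from the polar part of $Q_1$.

The Weyl algebra is studied in \S~\ref{sec:Weyl}, the character variety in \S~\ref{sec:characters} and the loop expansion in \S~\ref{sec:loop}. Theorem \ref{th:main} and Corollary \ref{cor:AJ} are proved in \S~\ref{sec:proof}, and Corollary \ref{cor:volume} in \S~\ref{sec:volume}. We do not prove Conjecture \ref{conj:AJ} in full: what is missing is discussed in \S~\ref{sec:remarks}.

\section{Modules over the formal Weyl algebra}
\label{sec:Weyl}

In this section, we attach a plane curve germ to a formal series, and we show that a pole of the series forces this germ to be larger than the horizontal axis.

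\subsection{The algebra $\W$}

Let $\W$ be the algebra of formal series $\sum c_{ijk}\,u^iv^jh^k$ with complex coefficients, where $h$ is central and
$$
vu-uv=h.
$$
Symmetrization identifies it with $\C[[u,v,h]]$ under the Moyal--Weyl product. We set
$$
S:=\W/h\W=\C[[u,v]],\qquad \cO:=\C[[u,h]]\subset\W,\qquad \V:=\C((u))[[h]].
$$
The class in $S$ of an element of $\W$ is its \emph{symbol}. Being $h$-adically complete, $\W$ is Noetherian. It acts on $\V$, with $u$ acting by multiplication and $v$ by $h\partial_u$.

For $Z\in\V$, let $\fb(Z)\subset S$ be the ideal of the symbols of all $P\in\W$ such that $PZ=0$. Thus
$$
\W Z/h\W Z\simeq S/\fb(Z).
$$

\subsection{Multiplicities}

Let $\fp$ be a prime of height one of $S$. For a finitely generated $S$-module $N$, we denote by $m_\fp(N)$ the length of $N_\fp$, which is finite if and only if $N$ is a torsion module. The next lemma is standard in deformation quantization (compare \cite{KS}).

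\begin{lemma}
\label{lem:submodule}
Let $\cJ\subset\cN$ be finitely generated $\W$-submodules of $\V$ such that $\cN/h\cN$ is a torsion $S$-module. Then $m_\fp(\cJ/h\cJ)\leq m_\fp(\cN/h\cN)$.
\end{lemma}

\begin{proof}
Let $\cJ'$ consist of the $x\in\cN$ such that $h^kx\in\cJ$ for some $k$. Then $\cJ'/h\cJ'$ embeds in $\cN/h\cN$. The module $T:=\cJ'/\cJ$ is finitely generated, hence killed by a power of $h$. Since $h$ is injective on $\V$, there is an exact sequence
$$
0\longrightarrow\Ker(h|_T)\longrightarrow\cJ/h\cJ\longrightarrow\cJ'/h\cJ'\longrightarrow T/hT\longrightarrow0.
$$
We extend $m_\fp$ to finitely generated $\W$-modules killed by a power of $h$, by summing over any finite filtration whose quotients are killed by $h$. By the Schreier refinement theorem, this is well defined and additive. Each $h^iT/h^{i+1}T$ is a quotient of $\cJ'/h\cJ'$, so $m_\fp(T)$ is finite. Therefore the kernel and the cokernel of $h|_T$ have the same multiplicity, and $m_\fp(\cJ/h\cJ)=m_\fp(\cJ'/h\cJ')$.
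\end{proof}

\subsection{Poles}

The following is where the Weyl relation is used in an essential way.

\begin{proposition}
\label{prop:pole}
Let $Z=Z_0+hZ_1+\cdots\in\V$, and assume that $Z_0$ has a pole at $u=0$. If $m_{(v)}(S/\fb(Z))\leq1$, then $\fb(Z)$ is contained in a prime of height one different from $(v)$.
\end{proposition}

\begin{proof}
Assume the contrary, and set $\cJ:=\W Z$. Every prime containing $\fb(Z)$ then contains $v$, so that $v$ is nilpotent on $\cJ/h\cJ$. Hence $\cJ/h\cJ$ is finitely generated over $\C[[u]]$, of rank $m_{(v)}(\cJ/h\cJ)\leq1$. As $\cJ\subset\V$ is $h$-adically separated, it is finitely generated over $\cO$.

The class of $Z$ in $\cJ/h\cJ$ is not a torsion element over $\C[[u]]$, because it maps to $Z_0\neq0$ in $\C((u))$. By Nakayama's lemma, $Z$ generates the localization of $\cJ$ at the prime $(h)$ of $\cO$. Note that $\cO_{(h)}$ is a subring of $\V$. Thus $\cJ=\mathfrak{d}Z$ for a finitely generated $\cO$-submodule $\mathfrak{d}\subset\cO_{(h)}$ containing $1$.

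Let $g$ be a least common denominator of $\mathfrak{d}$ in the factorial ring $\cO$. It is prime to $h$. The ideal $\fc:=g\mathfrak{d}$ contains $g$, so by minimality of $g$ its elements have no common prime factor. The series $G:=Z/g$ is a unit of $\V$, and $\cJ=\fc\,G$. We set
$$
r:=h\,\partial_uG/G\ \in h\V.
$$
For all $c\in\fc$, the element $v(cG)=(h\,\partial_uc+rc)\,G$ belongs to $\cJ$, whence $rc\in\cO$. As the elements of $\fc$ have no common factor, $r$ belongs to $\cO\cap h\V=h\cO$.

Let $G_0$ and $g_0$ be the reductions of $G$ and $g$ modulo $h$. We have shown that $\partial_uG_0/G_0\in\C[[u]]$, so $G_0$ has neither zero nor pole at $u=0$. Then $Z_0=g_0G_0$ has no pole, a contradiction.
\end{proof}

\section{The character scheme along the abelian line}
\label{sec:characters}

In this section, we collect the facts about characters that will be needed. Nilpotent functions matter, so we work with the finitely generated algebra
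$$
\cC:=\C[\Hom(\pi,\SL_2)]^{\SL_2}
$$
of invariant functions on the representation \emph{scheme}. Its complex points form $X$. The trace function of $\gamma\in\pi$ is denoted by $t_\gamma$.

\subsection{The ideal of the abelian line}

Restriction to the abelian line is the algebra map
$$
\varepsilon:\cC\longrightarrow R:=\C[M+M^{-1}],\qquad t_\gamma\longmapsto M^{\lk(\gamma,K)}+M^{-\lk(\gamma,K)}.
$$
We identify $R$ with $\C[t_\mu]\subset\cC$, and we set $\fa:=\Ker\varepsilon$.

\begin{lemma}
\label{lem:generic}
There is a non-zero $f\in R$ such that $f\fa\subset\fa^2$.
\end{lemma}

\begin{proof}
Choose $\beta\neq\pm1$ which is not a root. The adjoint module of $\rho_\beta$ is the sum of three lines, on which $\mu$ acts by $1$, $\beta^2$ and $\beta^{-2}$. The last two have no first cohomology since $\Delta(\beta^{\pm2})\neq0$. So the space of $1$-cocycles, which is the tangent space at $\rho_\beta$ to the representation scheme, has dimension $3$. The conjugates of diagonal representations form a subvariety of dimension $3$, with which the scheme must therefore coincide near $\rho_\beta$.

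It follows that the support of any $a\in\fa$ is a closed invariant subset disjoint from the closed orbit of $\rho_\beta$. There is a $b\in\cC$ vanishing on this support with $b(\chi_\beta)=1$, and a power of $b$ kills $a$. Hence $\fa$ is zero in the local ring of $\cC$ at $\chi_\beta$. The finitely generated $R$-module $\fa/\fa^2$ thus vanishes at one point, so it is a torsion module.
\end{proof}

\subsection{The local ring at a root}

Let $\alpha$ be a root, and set $M=\alpha e^u$. Since $\alpha\neq\pm1$, the completion of $R$ at $\chi_\alpha$ is $\C[[u]]$. The completion of $\cC$ at $\chi_\alpha$ is
$$
\Chat=\varprojlim_N\ \C[[u]]\otimes_R\cC/\fa^N.
$$
Formula \eqref{eq:ell} defines an element $\ell\in1+\fa\Chat$. We make $\Chat$ an $S$-algebra by $v\mapsto\log\ell$. Polynomials in $M,L$ are regarded as elements of $S$ by $M=\alpha e^u$ and $L=e^v$.

\begin{lemma}
\label{lem:local}
If $\alpha$ is tame, then $\Chat$ is a finitely generated torsion $S$-module and $m_{(v)}(\Chat)=1$. Any other prime of height one in its support contains $A_Y$ for some bifurcating curve $Y$ at $\alpha$.
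\end{lemma}

\begin{proof}
By tameness, the equation $\ell=1$ cuts out the abelian line near $(\chi_\alpha,\alpha)$. The Nullstellensatz gives $\fa^k\Chat\subset v\Chat$ for some $k$. Since $\Chat/\fa\Chat=\C[[u]]$, the quotient $\Chat/(u,v)\Chat$ is finite-dimensional, and $\Chat$ is finitely generated over $S$ by completeness.

The localization $\Chat_{(v)}$ is finite over the local ring $S_{(v)}$, so its Jacobson radical contains $v$, and hence $\fa$. The element $f$ of Lemma \ref{lem:generic} is invertible in it. By Nakayama's lemma, $\fa\Chat_{(v)}=0$, so that $\Chat_{(v)}=\C((u))$. This proves the first assertion.

In particular, $\Chat$ has dimension one. So the components $Y_1,\dots,Y_p$ of $\Xt$ through $(\chi_\alpha,\alpha)$, other than the abelian one, are curves (for the moment, $p$ may be zero). They are bifurcating by tameness. The function $(\ell-1)\prod_iA_{Y_i}(M,\ell)$ vanishes near $(\chi_\alpha,\alpha)$, so it is nilpotent in $\Chat$. The second assertion follows.
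\end{proof}

\subsection{Simple roots}

The next lemma is probably known to experts (compare \cite{HPS,Boyer}). We include a proof.

\begin{lemma}
\label{lem:simple}
Every simple root is tame.
\end{lemma}

\begin{proof}
Otherwise, there is a curve through $\chi_\alpha$ on which $t_\lambda=2$ and whose generic character is irreducible. We parametrize a branch of it at $\chi_\alpha$ by a formal variable $s$. After replacing $s$ by a root of $s$, the branch is the character of an absolutely irreducible representation over $\C((s))$. Its traces are integral, so it is conjugate to some $\rho:\pi\to\SL_2(\C[[s]])$. As $\alpha\neq\alpha^{-1}$, we may assume that $\rho(\mu)$ is diagonal and congruent to $\rho_\alpha(\mu)$ modulo $s$. Then $\rho(\lambda)$ is diagonal of trace $2$, so $\rho(\lambda)=1$.

The reduction of $\rho$ modulo $s$ is reducible, hence triangular. Replacing $s$ by $s^{1/2}$ and conjugating by a diagonal matrix, we arrange that the upper right entries of $\rho$ and its lower left entries have the same minimal order $k\geq1$. The diagonal entries are then multiplicative modulo $s^{2k}$. So, for $\gamma$ in the commutator subgroup $\pi'$, we can write
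$$
\rho(\gamma)=\begin{pmatrix}1+s^{2k}z(\gamma)+\cdots&s^kx(\gamma)+\cdots\\ s^ky(\gamma)+\cdots&1+\cdots\end{pmatrix}.
$$
Here $x,y:\pi'\to\C$ are non-zero homomorphisms, which conjugation by $\mu$ multiplies by $\alpha^2$ and $\alpha^{-2}$ respectively, and
$$
z(\gamma\delta)=z(\gamma)+z(\delta)+x(\gamma)y(\delta).
$$
Let $\Sigma$ be a Seifert surface. Writing $\lambda$ as the usual product of commutators in $\pi_1(\Sigma)\to\pi'$, we see that $z(\lambda)$ is, up to sign, the cup product of $x|_\Sigma$ and $y|_\Sigma$.

In dual bases, the two push-offs $H_1(\Sigma)\to H_1(E_K\setminus\Sigma)$ are given by a Seifert matrix $\Theta$ and its transpose. The conjugates of the image of $\pi_1(E_K\setminus\Sigma)$ by the powers of $\mu$ generate $\pi'$. Hence $x$ and $y$ restrict on $H_1(E_K\setminus\Sigma)$ to non-zero row vectors $\xi$ and $\eta$, and for some $\kappa\in\{\alpha^{2},\alpha^{-2}\}$ we have
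$$
\xi(\Theta-\kappa\Theta^T)=0,\qquad(\Theta-\kappa\Theta^T)\eta^T=0.
$$
Since $\kappa$ is a simple zero of $\det(\Theta-t\Theta^T)$, Jacobi's formula for the derivative gives $\xi\Theta^T\eta^T\neq0$. Finally, $\xi(\Theta-\Theta^T)=(1-\kappa^{-1})\xi\Theta$, so that
$$
\pm z(\lambda)=\xi\Theta\,(\Theta-\Theta^T)^{-1}(\eta\Theta)^T=\frac{\xi\Theta^T\eta^T}{1-\kappa^{-1}}\neq0.
$$
This contradicts $\rho(\lambda)=1$.
\end{proof}

\section{The loop expansion on the skein module}
\label{sec:loop}

In this section, we extend the loop expansion to the skein module of $E_K$, and we compare the number of loops with the order of vanishing along the abelian line. From now on, $q=e^h$.

\subsection{The skein module}

Let $\Sk$ be the Kauffman bracket skein module of $E_K$ over $\C[[h]]$, with Kauffman variable $-e^{h/2}$. For a framed link $\Gamma\subset E_K$ with $p$ components, we denote by $[\Gamma]$ its class multiplied by $(-1)^p$. By \cite{Bullock,PS}, there is an isomorphism
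\begin{equation}
\label{eq:BPS}
\Sk/h\Sk\overset{\simeq}{\longrightarrow}\cC,\qquad[\gamma_1\cup\dots\cup\gamma_p]\longmapsto t_{\gamma_1}\cdots t_{\gamma_p}.
\end{equation}
The image of $s\in\Sk$ is denoted by $\bar s$.

Let $V_n$ be the $n$-dimensional irreducible module of $U_q(\mathfrak{sl}_2)$. We define $\tau_n([\Gamma])$ to be $q-q^{-1}$ times the quantum invariant of $K\cup\Gamma\subset S^3$, where $K$ is $0$-framed and colored by $V_n$, and $\Gamma$ is colored by $V_2$. By the relation between $V_2$ and the Kauffman bracket \cite[Chapter 4]{Ohtsuki}, this defines a linear map $\tau_n:\Sk\to\C[[h]]$.

\subsection{The loop filtration}

Let $\cP:=\C[[w,h]]$ and $M:=e^w\in\cP$. An element of $\cP$ is determined by its specializations at $w=nh$ for all large integers $n$.

\begin{proposition}
\label{prop:loop}
There is a $\C[[h]]$-linear map $\tau:\Sk\to\cP$ which specializes to $\tau_n$ at $w=nh$, for all $n\geq1$. Moreover, every element of $\fa^{2N}$ has the form $\bar s$ with $\tau(s)\in h^N\cP$.
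\end{proposition}

\begin{proof}
We use the $R$-matrix state sum, in the form given for knots in \cite{Willetts}. Cut $K$ open, orient $\Gamma$, and draw the resulting tangle so that all crossings point upwards and $K$ has writhe zero. The tangle acts on $V_n$ by a scalar, and $\tau_n([\Gamma])$ is $q^n-q^{-n}$ times this scalar. Extrema contribute $1$ or $q^{\pm\mathsf H}$, and crossings contribute one of
\begin{align*}
\mathsf R&=q^{\mathsf H\otimes\mathsf H/2}\sum_{k\geq0}q^{k(k-1)/2}\,\mathsf E^k\otimes\mathsf F^{(k)},\\
\mathsf R^{-1}&=\Big(\sum_{k\geq0}(-1)^kq^{-k(k-1)/2}\,\mathsf E^k\otimes\mathsf F^{(k)}\Big)q^{-\mathsf H\otimes\mathsf H/2},
\end{align*}
where $\mathsf F^{(k)}=(q-q^{-1})^k\mathsf F^k/[k]!$. The module $V_n$ has a basis $e_0,\dots,e_{n-1}$ in which, with $M=q^n$,
\begin{gather*}
\mathsf He_i=(n-1-2i)e_i,\qquad\mathsf Ee_i=e_{i-1},\\
\mathsf F^{(k)}e_i=\begin{bmatrix}i+k\\k\end{bmatrix}\prod_{j=1}^k\big(Mq^{-i-j}-M^{-1}q^{i+j}\big)\,e_{i+k}.
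\end{gather*}
Here $e_{-1}=0$, and we call $i$ the \emph{index}. We compute the scalar by starting and ending with the index $0$ on $K$.

Now let $M=e^w$ be formal and let the indices be arbitrary non-negative integers. The factors $q^{\pm(n-1)^2/2}$ produced by the self-crossings of $K$ cancel each other, because the writhe is zero. All other factors belong to $\cP$. A state which uses the terms $k_1,k_2,\dots$ at the self-crossings of $K$ has its weight in the ideal $(w,h)^{k_1+k_2+\cdots}$, and there are finitely many states for given $k_1,k_2,\dots$. So the state sum converges in $\cP$. At $w=nh$, the states in which some index is at least $n$ have weight zero. We define $\tau([\Gamma])$ as $M-M^{-1}$ times this sum. It specializes to $\tau_n([\Gamma])$ for all $n$, and hence it factors through $\Sk$.

To prove the second assertion, let us call \emph{site} an extremum of $\Gamma$ or a crossing which involves $\Gamma$. We split the operator at each site into a \emph{principal term} and other terms.
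\begin{itemize}
\item At an extremum or a self-crossing of $\Gamma$, the principal term is the value at $h=0$. The remainder is divisible by $h$.
\item At a crossing of sign $\pm$ between $K$ and $\Gamma$, the principal term acts by the identity on $K$ and by $M^{\pm\mathsf H/2}$ on $V_2$. The rest of the term $k=0$ is divisible by $h$ and preserves the index. The term $k=1$ either \emph{raises} the index by one, or \emph{lowers} it by one. In the latter case, $\mathsf F^{(1)}$ acts on $V_2$, so that the term is divisible by $h$. The terms $k\geq2$ vanish.
\end{itemize}
A self-crossing of $K$ raises and lowers the index by the same amount. Therefore, in every state, the number of raising sites equals the number of lowering sites.

Suppose that all the sites on a component $\gamma$ of $\Gamma$ carry their principal term. Then $\gamma$ has no effect on the other strands, and it contributes the factor $M^{\lk(\gamma,K)}+M^{-\lk(\gamma,K)}=\varepsilon(t_\gamma)$.

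The ideal $\fa^{2N}$ is spanned by products $a_1\cdots a_{2N}$ with $a_j\in\fa$. Write $a_j=\sum_ic_{ji}\overline{[\Gamma_{ji}]}$ with $c_{ji}\in\C$, and draw all the links $\Gamma_{ji}$ disjointly in a single diagram. By \eqref{eq:BPS}, the product is the class of
$$
s:=\sum_{i_1,\dots,i_{2N}}c_{1i_1}\cdots c_{2N\,i_{2N}}\,[\Gamma_{1i_1}\cup\dots\cup\Gamma_{2N\,i_{2N}}].
$$
We group the terms of $\tau(s)$ according to the set $I$ of those $j$ such that the $j$-th link passes through a non-principal site. If $j\notin I$, summation over $i_j$ produces the factor $\varepsilon(a_j)=0$. So only $I=\{1,\dots,2N\}$ contributes. Consider such a state, with $a$ raising sites, $a$ lowering sites and $b$ other non-principal sites. A raising or lowering site involves one of the $2N$ links, and any other site involves at most two. Hence $2a+2b\geq2N$. The weight of the state is divisible by $h^{a+b}$, which concludes the proof.
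\end{proof}

\subsection{The boundary cylinder}

For a simple closed curve $\gamma$ on $\partial E_K$, with the surface framing, let $\gamma\cdot s$ be obtained by stacking $[\gamma]$ on $s\in\Sk$ in a collar of the boundary. Its class in $\cC$ is $t_\gamma\bar s$. Let $L$ act on $\cP$ by $w\mapsto w+h$. The following formulas are those of \cite{FGL}, in our conventions.

\begin{lemma}
\label{lem:boundary}
For all $s\in\Sk$, we have
\begin{gather*}
\tau(\mu\cdot s)=(M+M^{-1})\,\tau(s),\qquad\tau(\lambda\cdot s)=(L+L^{-1})\,\tau(s),\\
\tau(\lambda\mu\cdot s)=q^{1/2}(ML+M^{-1}L^{-1})\,\tau(s).
\end{gather*}
\end{lemma}

\begin{proof}
We specialize at $w=nh$ with $n\geq2$. A meridian colored by $V_2$ acts on $V_n$ by $q^n+q^{-n}$. The second formula expresses $V_n\otimes V_2=V_{n+1}\oplus V_{n-1}$. Let $\theta_n:=q^{(n^2-1)/2}$. The same decomposition, applied to $K$ with framing $+1$, gives $\theta_n\tau_n(\lambda\mu\cdot s)=\theta_{n+1}\tau_{n+1}(s)+\theta_{n-1}\tau_{n-1}(s)$, which is the third formula.
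\end{proof}

In particular, $\Sk$ is an $R$-module through $\mu$, and $\tau$ is $R$-linear.

\begin{lemma}
\label{lem:rational}
For all $s\in\Sk$ and $j\geq0$, the coefficient of $h^j$ in $\tau(s)$ is a rational function of $M$.
\end{lemma}

\begin{proof}
This holds for the empty link $\varnothing$, since $\tau(\varnothing)=\sum_jQ_j(M)h^j$ by Theorem \ref{th:MMR}. We proceed by induction on $j$, for all $s$ at once. Let $N>j$. With $f$ as in Lemma \ref{lem:generic}, we have $f^{2N}(\bar s-\varepsilon(\bar s))\in\fa^{2N}$. By Proposition \ref{prop:loop},
$$
f^{2N}\cdot\big(s-\varepsilon(\bar s)\cdot\varnothing\big)=s'+hs''\quad\text{with }\tau(s')\in h^N\cP.
$$
Applying $\tau$ and taking the coefficient of $h^j$ gives the result.
\end{proof}

Thus, given a root $\alpha$, we can substitute $M=\alpha e^u$ in each coefficient of $\tau(s)$ and expand at $u=0$. We obtain a $\C[[h]]$-linear map
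$$
\tau_\alpha:\Sk\longrightarrow\V.
$$
The substitution preserves divisibility by $h^N$, and it turns the operators $M$ and $L$ into $\alpha e^u\in\W$ and $e^v\in\W$.

\section{The support of the loop expansion}
\label{sec:proof}

In this section, we prove Theorem \ref{th:main} and Corollary \ref{cor:AJ}. We fix a tame root $\alpha$, and we set $Z:=\tau_\alpha(\varnothing)\in\V$.

\subsection{A finitely generated module}

The skein module itself has no evident finiteness property over the boundary. Its image in $\V$ is better behaved.

\begin{proposition}
\label{prop:finite}
There is a finitely generated $\W$-submodule $\cN\subset\V$ containing $Z$, such that the $S$-module $\cN/h\cN$ is a quotient of $\Chat$.
\end{proposition}

\begin{proof}
For $N\geq1$, let $\cN_N$ be the image of $\cO\cdot\tau_\alpha(\Sk)$ in $\V/h^N\V$. The element $M-M^{-1}$ is a unit of $\cO$, and Lemma \ref{lem:boundary} gives
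\begin{equation}
\label{eq:L}
e^v\,\tau_\alpha(s)=\frac{q^{-1/2}\,\tau_\alpha(\lambda\mu\cdot s)-M^{-1}\,\tau_\alpha(\lambda\cdot s)}{M-M^{-1}}.
\end{equation}
So $\cN_N$ is stable under $e^v$. As $v$ is nilpotent on $\V/h^N\V$, it acts there as a polynomial in $e^v$. Hence $\cN_N$ is a $\W$-module.

By \eqref{eq:BPS} and the $R$-linearity of $\tau$, the rule $g\otimes\bar s\mapsto g\,\tau_\alpha(s)$ defines a surjection from $\C[[u]]\otimes_R\cC$ onto $\cN_N/h\cN_N$. It kills $\fa^{2N}$ by Proposition \ref{prop:loop}. Comparing \eqref{eq:ell} with \eqref{eq:L}, we see that it carries multiplication by $\ell$ to the action of $e^v$. We thus have an $S$-linear surjection
\begin{equation}
\label{eq:surjection}
\Chat\longrightarrow\cN_N/h\cN_N.
\end{equation}

By Lemma \ref{lem:local}, there are $s_1=\varnothing,s_2,\dots,s_r\in\Sk$ whose classes generate $\Chat$ over $S$. Define
$$
\Phi:\W^r\longrightarrow\V,\qquad(P_i)_i\longmapsto\sum_iP_i\,\tau_\alpha(s_i),
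$$
and let $\cN$ be the image of $\Phi$. Since \eqref{eq:surjection} is onto and $h$ is nilpotent on $\cN_N$, the reduction $\Phi_N:\W^r\to\cN_N$ of $\Phi$ is onto as well.

It remains to show that $S^r\to\cN/h\cN$ factors through the surjection $S^r\to\Chat$. Let $P\in\W^r$ be such that its symbol maps to zero in $\Chat$. Then $\Phi_N(P)\in h\cN_N$ for every $N$, so that the affine subspaces
$$
D_N:=\{P'\in\W^r\ |\ P-hP'\in\Ker\Phi_N\}
$$
are non-empty. They form a decreasing sequence.

We give $\W^r$ the topology of a product of copies of the discrete field $\C$. It is then linearly compact: continuous linear maps between such spaces have closed images, and a decreasing sequence of non-empty closed affine subspaces has a common point. The submodule $\Ker\Phi_N$ is finitely generated, hence closed, so each $D_N$ is closed. If $P'$ belongs to all of them, then $\Phi(P)=h\Phi(P')\in h\cN$.
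\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{th:main}]
By Lemma \ref{lem:local}, Proposition \ref{prop:finite} and Lemma \ref{lem:submodule} applied to $\W Z\subset\cN$, we have
\begin{equation}
\label{eq:inequality}
m_\fp\big(S/\fb(Z)\big)\leq m_\fp(\Chat)
\end{equation}
for every prime $\fp$ of height one. In particular, $m_{(v)}(S/\fb(Z))\leq1$. The reduction of $Z$ modulo $h$ is $Q_0(\alpha e^u)$, which has a pole at $u=0$. Proposition \ref{prop:pole} provides a prime $\fp\neq(v)$ of height one containing $\fb(Z)$. By \eqref{eq:inequality}, it lies in the support of $\Chat$. So $A_Y\in\fp$ for some bifurcating curve $Y$, by Lemma \ref{lem:local}.

Let $B$ be a recurrence. The element $B\tau(\varnothing)$ of $\cP$ vanishes at $w=nh$ for all large $n$, so it is zero. Its coefficients are rational in $M$, and re-expanding them at $\alpha$ gives $BZ=0$, where $B$ is now regarded as an element of $\W$. The symbol of this element is $B|_{q=1}$. Hence both $B|_{q=1}$ and $A_Y$ belong to $\fp$. Two coprime polynomials generate an ideal of finite codimension in $S$, which cannot be contained in $\fp$. Since $A_Y$ is irreducible, it divides $B|_{q=1}$.

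Assume now that $\alpha$ is simple. The map $\Xt\to X$ is \'etale, so by Theorem \ref{th:HPS} the variety $\Xt$ has exactly two branches at $(\chi_\alpha,\alpha)$: the abelian one and the germ of $Y$. Thus $Y$ is unique, and the only prime of height one other than $(v)$ in the support of $\Chat$ is the ideal of the image of this germ. By \eqref{eq:inequality}, this ideal is the unique prime of height one, other than $(v)$, which contains $\fb(Z)$. This description depends only on $Z$, hence only on $J_K$ and $\alpha$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:AJ}]
Reducing $\Ahat_K\tau(\varnothing)=0$ modulo $h$ shows that $L-1$ divides $\Ahat_K|_{q=1}$. In case (1), the polynomials $A_K$ and $\Ahat_K|_{q=1}$ have rational coefficients, and they have a common factor by Theorem \ref{th:main}. So the first divides the second.

In case (2), every non-abelian component of $\Xt$ lies over a curve $X_\alpha$ with $\alpha$ simple. Since $\Xt$ is a finite cover of an open subset of $X$, this component contains $(\chi_\alpha,\alpha)$ or $(\chi_\alpha,\alpha^{-1})$. It is therefore the bifurcating curve at one of the simple roots $\alpha^{\pm1}$, and Theorem \ref{th:main} applies to it.
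\end{proof}

\section{Hyperbolic volume}
\label{sec:volume}

In this section, we prove Corollary \ref{cor:volume}. When $K$ is hyperbolic, every representation $\rho:\pi\to\SL_2(\C)$ has a volume $\Vol(\rho)$, which is invariant under conjugation. We use the following properties, for which we refer to \cite[\S 4.5]{CCGLS} and \cite{Dunfield,Francaviglia}.
\begin{enumerate}
\item We have $|\Vol(\rho)|\leq\vol(K)$, and $\Vol(\rho)=0$ if $\rho$ is reducible.
\item As the character of $\rho$ tends to that of a discrete faithful representation, $|\Vol(\rho)|$ tends to $\vol(K)$.
\item Along a smooth path of representations with peripheral eigenvalues $(M,L)$, where $M\neq\pm1$, the variation of $\Vol$ is a universal constant times the integral of $\log|L|\,d\arg M-\log|M|\,d\arg L$.
\end{enumerate}

\begin{proof}[Proof of Corollary \ref{cor:volume}]
Let $\alpha$ be a simple root such that $X_\alpha$ contains a discrete faithful character $\chi_{\rm hyp}$. By Theorem \ref{th:MMR}, the knots $K$ and $K'$ have the same Alexander polynomial, so $\alpha$ is also a simple root for $K'$. Let $Y$ and $Y'$ be the bifurcating curves at $\alpha$ of the two knots. By Theorem \ref{th:main}, they map to the same plane curve, and their germs at the base points map to the same branch. So their normalizations map to the normalization of the plane curve, and the two base points have the same image.

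Take an irreducible component of the fiber product of these two maps through the pair of base points, and normalize it. We get a smooth connected curve $C$, with a point $c_0$ and non-constant maps to $Y$ and $Y'$. These maps send $c_0$ to the base points and induce the same functions $(M,\ell)$ on $C$.

The image of $C$ in $X_\alpha$ misses only finitely many points. So there is a smooth path in $C$, starting at $c_0$, whose endpoint maps as close as we wish to $\chi_{\rm hyp}$. We can assume that it maps to irreducible characters for both knots, except at $c_0$. After a ramified change of parameter at $c_0$, the two paths of characters lift to smooth paths of representations $\rho_t$ and $\rho'_t$, for $t\in[0,1]$. Both $\rho_0$ and $\rho'_0$ are reducible, so $\Vol(\rho_1)=\Vol(\rho'_1)$ by (1) and (3). Properties (1) and (2) now give $\vol(K)\leq\vol(K')$.

If both knots are visible, their volumes are therefore equal. There are finitely many hyperbolic $3$-manifolds of a given volume \cite{Thurston}, and knots are determined by their complements \cite{GordonLuecke}. This proves the last assertion.
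\end{proof}

\section{Remarks and questions}
\label{sec:remarks}

\subsection{The two halves of the AJ conjecture}

Theorem \ref{th:main} concerns only the components of $X$ which meet the abelian line. In particular, it says nothing when $\Delta=1$. It also does not exclude that $\Ahat_K|_{q=1}$ has factors which are foreign to $A_K$.

For two-bridge knots, L\^e \cite{Le} proved that every irreducible factor of $\Ahat_K|_{q=1}$ involving $L$ divides $(L-1)A_K$. So Conjecture \ref{conj:AJ} holds for every two-bridge knot satisfying one of the hypotheses of Corollary \ref{cor:AJ}. Hypothesis (2) allows any number of components.

\begin{remark}
For the right-handed trefoil, the most singular terms of $Z$ at a root are proportional to $u^{-1}+\frac{h}{6}u^{-3}+\cdots$, and they are killed by $v(v+6u)$. The prime of Theorem \ref{th:main} is $(v+6u)$, which is the germ at $(\alpha,1)$ of the curve $LM^6+1=0$.
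\end{remark}

\subsection{Multiple roots}

At a tame multiple root there may be several bifurcating curves, and we have only shown that one of them is detected by $J_K$.

\begin{question}
Let $\alpha$ be a tame root. Does $\fb(Z)$ vanish on the image of every branch of $\Xt$ at $(\chi_\alpha,\alpha)$?
\end{question}

Tameness was used only through Lemma \ref{lem:local}. Without it, $\Chat$ need not be finitely generated over $S$, and $(v)$ may occur with higher multiplicity.

\begin{question}
Does the first assertion of Theorem \ref{th:main} hold for all roots, if components of $\Xt$ of any dimension are allowed?
\end{question}

\end{document}
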